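\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\sR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
\newcommand{\sY}{\mathcal Y}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}

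\title{DAO for curves on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Dynamical Andr\'e-Oort theorem for curves from rational maps to endomorphisms of $\P^k$, for every $k$. An unstable one-parameter family over $\Qb$ has infinitely many postcritically finite members if and only if it has at most one independent critical orbit. We deduce this from a Bogomolov type theorem for the active components of the critical hypersurface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
An endomorphism of $\P^k$ is \emph{postcritically finite} (PCF) if each irreducible component of its critical hypersurface has a finite forward orbit. For $k=1$, the Dynamical Andr\'e-Oort (DAO) conjecture of Baker and DeMarco \cite{BD} describes the families with many PCF members in terms of critical orbit relations. Ji and Xie proved it for families over a curve \cite{JX1}, and recently over any base \cite{JX2}. Here we prove the statement for curves for every $k$.

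A \emph{family} is a morphism
$$f:X:=\La\times\P^k\to X,\qquad (t,x)\mapsto(t,f_t(x)),$$
defined over $\Qb$, where $\La$ is a smooth irreducible curve and each $f_t$ has algebraic degree $d\geq2$. Let $\pi:X\to\La$ be the projection, $\omega$ the Fubini-Study form of $\P^k$, and $T=\lim d^{-n}(f^n)^*\omega$ the relative Green current. Let $\KK$ be an algebraic closure of $\Qb(\La)$.

A \emph{critical component} is an irreducible component $Z$ of the critical hypersurface of $f$ over $\KK$. After a finite base change we view it as a hypersurface of $X$, with fibers $Z_t$. It is \emph{active} if $T^k\wedge[Z]\neq0$, and \emph{passive} otherwise. The family is \emph{unstable} if some critical component is active; this is the notion of \cite{BBD}.

Two irreducible hypersurfaces $Z,Z'$ of $\P^k_\KK$ are \emph{dynamically related} if
$$\bigcup_{n\geq0}f^n(Z)\times f^n(Z')\quad\text{is not Zariski dense in }\P^k_\KK\times\P^k_\KK .$$
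The family has \emph{at most one independent critical orbit} if any two critical components, equal or not, are dynamically related. For $k=1$ these are the definitions of \cite{JX1}, and every point is related to itself. For $k\geq2$, being related to itself is a strong condition on a hypersurface.

\begin{thm}\label{dao}
Let $k\geq1$ and let $f$ be an unstable family. The following are equivalent:
\begin{enumerate}
\item[(i)] $f_t$ is PCF for infinitely many $t\in\La(\C)$;
\item[(ii)] the family has at most one independent critical orbit.
\end{enumerate}
In a stable family, either every $f_t$ is PCF or none is.
\end{thm}

For example, $(z^2+t,w^2+t)$ and the symmetric powers of $z^2+t$ satisfy both conditions. No class of maps is excluded from the theorem. In particular it covers skew products and maps with Latt\`es or monomial factors.

\subsection{A Bogomolov type generalization}
For $t\in\La(\Qb)$, let $\widehat h_{f_t}(Z_t)\geq0$ be the canonical height of the divisor $Z_t$. It vanishes when $Z_t$ is preperiodic.

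\begin{thm}\label{bogo}
Let $Z,Z'$ be active critical components of a family, possibly equal. The following are equivalent:
\begin{enumerate}
\item[(i)] $Z_t$ and $Z'_t$ are both preperiodic for infinitely many $t$;
\item[(ii)] $Z$ and $Z'$ are dynamically related;
\item[(iii)] for every $\ep>0$, infinitely many $t\in\La(\Qb)$ satisfy $\widehat h_{f_t}(Z_t)+\widehat h_{f_t}(Z'_t)<\ep$.
\end{enumerate}
\end{thm}

The main case is $Z=Z'$, which has no counterpart for $k=1$. It says that small heights always come from one-dimensional dynamics.

\begin{thm}\label{structure}
Let $Z$ be an active critical component. Assume that $\widehat h_{f_{t_i}}(Z_{t_i})\to0$ for a sequence of distinct $t_i\in\La(\Qb)$. Then there are integers $l,p\geq1$ and, over $\KK$, a non-constant algebraic family of hypersurfaces $(H_y)_{y\in\P^1}$, a rational function $R$ of degree $d^p$ which is not PCF, and a point $a\in\P^1$, such that
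$$f^l(Z)=H_a\qquad\text{and}\qquad f^p_*H_y=d^{(k-1)p}H_{R(y)}\quad\text{for all }y.$$
\end{thm}

So if $f$ is unstable and no iterate of its generic fiber preserves a one-parameter family of hypersurfaces, then the critical height is bounded below by a positive constant outside a finite subset of $\La(\Qb)$.

\begin{rem}
For $k=1$, Theorems \ref{dao} and \ref{bogo} amount to the main theorem of \cite{JX1}. We do not reprove that case: the passage from Theorem \ref{structure} to two distinct components uses \cite{JX2}. For $k\geq2$ we do not treat bases of higher dimension, or families not defined over $\Qb$.
\end{rem}

\subsection{Previous results}
For $k=1$, DAO for curves of polynomials was proved by Baker and DeMarco \cite{BD} over the affine line and by Favre and Gauthier \cite{FG} in general. Besides the full conjecture for $k=1$, the paper \cite{JX2} proves the relative Manin-Mumford and Bogomolov conjectures of DeMarco and Mavraki \cite{DM} for non-exceptional split maps of $(\P^1)^k$.

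For endomorphisms of $\P^k$ with $k\geq2$, Gauthier, Taflin and Vigny \cite{GTV} proved that PCF maps are not Zariski dense in the space of all endomorphisms; see also \cite{GT}. Their proof uses particular open sets of bifurcations, which a given curve need not meet. Noytaptim and Zhong \cite{NZ} studied the subvarieties with dense PCF points in the space of quadratic polynomial skew products of $\P^2$. In the direction of Theorem \ref{structure}, endomorphisms of $\P^2$ preserving a web are described in \cite{DJ,FP}.

\subsection{Sketch of the proof}
We take the general plan from \cite{JX1}: compare parameter space and phase space at a typical parameter, produce local symmetries of a measure, and confront them with an arithmetic separation estimate. In \cite{JX1} the symmetries come from two critical points. Here they come from the many local branches of the single hypersurface $Y_n=f^n(Z)$. We assume that the degree of $Y_n$ tends to infinity along a set of density one, and look for a contradiction.

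\subsubsection{Step 1: Arithmetic intersections}
The Hodge index theorem compares two natural measures on a subvariety of small height. For the critical hypersurface itself, a comparison of this kind was obtained by equidistribution in \cite{GTV}. We also show that intersecting with a hypersurface of height zero keeps heights small, and that the branches of $Y_n$ repel each other (Section \ref{arith}).

\subsubsection{Step 2: Similarity}
A positive proportion of $Y_n$ consists of graphs $t=\varphi(x)$ over a fixed ball. We count them by Morse theory, in the spirit of the theory of laminar and woven currents \cite{Du,Di,DGV}. After rescaling, they give local factorizations $T_t^k=\varphi^*\nu\wedge T_t^{k-1}$ of the Green measure. Intersections of several graphs give similar factorizations along the level sets (Sections \ref{sheets} and \ref{inter}).

\subsubsection{Step 3: Local symmetries}
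The repulsion forces $\nu$ to have symmetries arbitrarily close to the identity. By an argument of Levin \cite{Le}, $\nu$ is invariant under translations. This produces an invariant local foliation with a transverse affine structure. Since $Z$ is critical, it must be transverse to this foliation, while $Y_n$ becomes tangent to it. The factorizations show that this is impossible (Section \ref{rigid}).

\subsubsection{Step 4: Reduction to dimension one}
Bounded degrees give a periodic curve in a space of divisors, and the theorems follow (Section \ref{final}).

\subsection{Conventions}
The letters $C,c$ denote positive constants independent of $n$. If $B$ is a ball, $2B$ is the concentric ball of twice the radius. We write $T_t$ for the Green current of $f_t$ and $\mu_{f_t}=T_t^k$ for its Green measure, which is ergodic. We freely use the calculus of currents with continuous potentials, including the Chern-Levine-Nirenberg (CLN) inequality \cite{DS}. We also use the following facts, in which $g$ is an endomorphism of $\P^k$ of degree $d$.
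\begin{enumerate}
\item[(F1)] Let $S$ be a positive closed $(1,1)$-current with H\"older potentials on a manifold of dimension $p$, such as a pullback of $T$. Then locally $S^p\{|u|<\ep\}\leq C\ep^\alpha$ with $\alpha>0$, uniformly for $u$ in a compact set of non-zero holomorphic functions \cite{DNS}.
\item[(F2)] The preimages of a point outside a proper totally invariant algebraic set equidistribute to $\mu_g$ \cite[Section 1.4]{DS}.
\item[(F3)] For $x$ outside the forward orbit of the critical set and $\ep>0$, there is a ball around $x$ on which $g^l$ has at least $(1-\ep)d^{kl}$ inverse branches, whose diameters tend to $0$ uniformly as $l\to\infty$ \cite[Section 1.4]{DS}.
\item[(F4)] On a neighborhood of $\mu_g$-a.e. point $x$, some sequence of inverse branches of iterates of $g$ converges uniformly to the constant $x$. This follows from the contraction of typical inverse branches \cite{BrD} and Poincar\'e recurrence.
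\end{enumerate}

\section{Small parameters and arithmetic intersections}\label{arith}

In Sections \ref{arith}--\ref{rigid} we assume $k\geq2$ and fix $Z$ and $(t_i)$ as in Theorem \ref{structure}. Let $Y_n=f^n(Z)$, with its reduced structure, and let $D_n$ be the degree of its fibers. Our goal is the following statement.

\begin{thm}\label{bounded}
The sequence $D_n$ is bounded on a set of positive upper density.
\end{thm}

\subsection{Heights}
We shrink $\La$ so that it is affine and $f$ is given by forms with regular coefficients. Everything is defined over a number field $K\subset\C$, which we take to be non-real. We use the adelic line bundles of Yuan and Zhang \cite[Chapters 4--6]{YZ2}, and we omit $\pi^*$ from the notation.

Let $\ov L$ be the canonical adelic line bundle of $f$. It is the limit of the nef model bundles $\ov L_j=d^{-j}(f^j)^*\ov{O}(1)$. Its curvature is $T$, and $f^*\ov L=d\ov L$. There is a nef effective arithmetic divisor $\ov E$ on a projective model of $\La$, disjoint from $\La$, containing the bad reduction of $f$ and with Green function at least $1$, such that
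\begin{equation}\label{tate}
-Cd^{-j}\ov E\leq\ov L-\ov L_j\leq Cd^{-j}\ov E.
\end{equation}

A $K$-irreducible subvariety $V\subseteq X$ is \emph{horizontal} if it dominates $\La$. Let $p=\dim V$, and let $\deg V$ be the degree of its fibers. Put $\gamma(V)=\int_VT^p$. This is the geometric intersection number $L^p\cdot V$, that is, the canonical height of $V$ over the function field. By \eqref{tate},
\begin{equation}\label{naive}
\Big|\gamma(V)-\int_V\omega^p\Big|\leq C\deg V.
\end{equation}

The Deligne pairing of $k$ copies of $\ov L|_Z$ is a nef adelic line bundle on $\La$ of degree $\gamma(Z)>0$. Its height function is $t\mapsto\widehat h_{f_t}(Z_t)$. Let $\ov M$ be its multiple of degree one. The curvature of $\ov M$ is the probability measure
$$\mu=\gamma(Z)^{-1}\pi_*(T^k\wedge[Z]).$$
The sequence $(t_i)$ is small for $\ov M$. The fundamental inequality, the height inequality and the equidistribution theorem \cite[Sections 5.3, 5.4]{YZ2} give three facts: $\ov M^2=0$, the $t_i$ have bounded Weil height, and their Galois orbits over $K$ equidistribute to $\mu$.

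For $V$ horizontal of dimension $p$, put
$$h(V)=\ov L^p\cdot\ov M\cdot V\geq0.$$
We extend $\deg$, $\gamma$ and $h$ linearly to cycles, ignoring the components which are not horizontal. We have $h(Z)=\gamma(Z)\ov M^2=0$. By the projection formula, $\ov L^{k+2}=0$ and
\begin{equation}\label{zero}
h(X)=0,\qquad h\big((f^l)^*Y_n\big)=0,\qquad \frac{\gamma(Y_n)}{D_n}=d^n\,\frac{\gamma(Z)}{\deg Z}.
\end{equation}

\subsection{The Hodge index inequality}

\begin{lem}\label{hodge}
Let $V$ be horizontal of dimension $p$ and put $c_V=\gamma(V)/\deg V$. Let $\alpha$ be a real smooth function with compact support in the smooth locus of the normalization of $V(\C)$. Then
$$\Big|\int\alpha\,(T^p-c_VT^{p-1}\wedge\pi^*\mu)\Big|^2\leq C\,c_V\,h(V)\int d\alpha\wedge d^c\alpha\wedge T^{p-1},$$
where $C$ does not depend on $V$ or $\alpha$.
\end{lem}

\begin{proof}
If $\ov N$ is integrable on a resolution of $V$ and $N\cdot L^{p-1}=0$, then $\ov N^2\cdot\ov L^{p-1}\leq0$. On a projective variety with $L$ big, this is the Hodge index theorem \cite{YZ1}. Our case follows by taking limits: replace $\ov L$ by $\ov L_j$ plus a small ample bundle, and correct the model approximations of $\ov N$ by a small multiple of $\ov E$ to keep the degree zero.

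Take $\ov N=\ov L-c_V\ov M+u\,\ov O(\alpha)$ with $u$ real, where $\ov O(\alpha)$ is the trivial bundle with weight $\alpha$ at the place $K\subset\C$. Since $\ov M^2=0$ and $\ov L$ is nef,
$$(\ov L-c_V\ov M)^2\cdot\ov L^{p-1}\cdot V\geq-2c_Vh(V).$$
The lemma follows by taking the discriminant of the resulting quadratic inequality in $u$.
\end{proof}

\subsection{Intersection with a hypersurface of height zero}

\begin{lem}\label{smallint}
Let $Y$ be an effective divisor on $X$ with horizontal components and $h(Y)=0$. Let $\ep>0$. There are $C>0$ and a proper closed subset $\sE\supseteq Y$ of $X$ such that every horizontal $V\not\subseteq\sE$ of dimension $p\geq2$ satisfies
$$h(V\cdot Y)\leq\ep\deg V+C\,h(V).$$
\end{lem}

\begin{proof}
Put $I(\ov N,V)=\ov N\cdot\ov L^{p-1}\cdot\ov M\cdot V$. We first find an effective integrable arithmetic divisor $\ov D$, on a projective model of $X$, which restricts to $Y$ on $X$ and has $I(\ov D,X)<\ep$.

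Choose a projective model $\mathcal B$ of $\La$ on which the equation $F$ of $Y$ defines a morphism to the projective space of forms. Then $Y$ extends to a divisor of $\P^k_{\mathcal B}$ which is flat over $\mathcal B$. With the Green function $-\log\big(|F(x)|/\|F\|\|x\|^{\deg Y}\big)$, it is an effective nef arithmetic divisor $\ov Y$. For an integer $\rho>0$, put
$$\ov D_\rho=\max(\ov Y,\rho\ov E)-\rho\ov E$$
on the blow-up of $Y\cap\rho E$. This divisor is effective. The maximum is nef, because it exceeds the nef divisors $\ov Y$ and $\rho\ov E$ by effective divisors with disjoint supports, and its metric is locally a maximum of two psh weights.

A product containing the factor $\ov E\cdot\ov M$ equals this number times an intersection number on the generic fiber of $\pi$. Hence the term $\rho\ov E$ contributes nothing to $\ov D_\rho\cdot(\ov L^k-\ov L_j^k)\cdot\ov M$, and \eqref{tate} gives
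\begin{equation}\label{unif}
\big|I(\ov D_\rho,X)-\ov D_\rho\cdot\ov L_j^k\cdot\ov M\big|\leq Cd^{-j}
\end{equation}
with $C$ independent of $\rho$ and $j$.

Fix $j$ and extend $Y'=f^j_*Y$ to $\ov Y'$ in the same way, after blowing up $\mathcal B$. Since $F$ divides the equation of $(f^j)^*Y'$, Gauss's lemma gives $\ov Y\leq(f^j)^*\ov Y'+\rho_0\ov E$ for some $\rho_0$. Let $\rho\geq\rho_0$, so that $D_\rho\leq(f^j)^*Y'$. Let $\ov M'$ be a model approximation of $\ov M$ on a blow-up $\mathcal B'$ of $\mathcal B$. The bundles $\ov L_j$ and $\ov M'$ are pulled back by $f^j$ from $\P^k_{\mathcal B'}$. As $Y'$ is flat over $\mathcal B'$, a component of $D_\rho$ which does not dominate $\mathcal B'$ has an image of codimension at least two, so it contributes nothing. Thus $\ov D_\rho\cdot\ov L_j^k\cdot\ov M'$ is the sum of $\ov L_j^k\cdot\ov M'\cdot Y$ and of the integral of the Green function of $\ov D_\rho$. On each fiber of $\pi$, this integral is at most
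$$\int_{\P^k}\max(g_{Y'}-\rho+\rho_0,0)\,\omega^k,$$
where $g_{Y'}$ is the Green function of $\ov Y'$. This tends to $0$ as $\rho\to\infty$, uniformly in the fiber. Letting $\ov M'\to\ov M$, we get
$$\lim_{\rho\to\infty}\ov D_\rho\cdot\ov L_j^k\cdot\ov M=\ov L_j^k\cdot\ov M\cdot Y.$$
The right side tends to $h(Y)=0$ as $j\to\infty$. By \eqref{unif}, we can take $\ov D=\ov D_\rho$ with $\rho$ large.

Let $\ov N$ be a constant minus $\ov D$, the constant being chosen so that $I(\ov N,V)=\ep\deg V-I(\ov D,V)$. Then $I(\ov N,X)>0$. For $A>0$ the bundle $\ov H=\ov L+A\ov M$ is nef and $\ov H^{k+2}=0$. If $A$ is large,
$$\ov H^{k+1}\cdot\ov N=\ov L^{k+1}\cdot\ov N+(k+1)A\,I(\ov N,X)>0.$$
The arithmetic Siu inequality \cite[Section 5.2]{YZ2} states that $\widehat{\vol}(\ov P-\ov Q)\geq\ov P^{k+2}-(k+2)\ov P^{k+1}\cdot\ov Q$ for nef $\ov P,\ov Q$. So $\ov H+\eta\ov N$ has positive volume for a small rational $\eta>0$, and some multiple of it is an effective adelic divisor. Let $\sE$ be the union of $Y$ and the support of this divisor in $X$. For $V\not\subseteq\sE$,
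$$0\leq I(\ov H+\eta\ov N,V)\leq h(V)+\eta\big(\ep\deg V-h(V\cdot Y)\big).\qedhere$$
\end{proof}

\subsection{Separation of branches}
Let $\operatorname{dist}\leq1$ be the chordal distance and $d\ell$ the invariant probability measure on the lines of $\P^k$.

\begin{lem}\label{repulsion}
For all $n$,
$$\iint\sum_{x\neq x'\in Y_{n,t}\cap\ell}-\log\operatorname{dist}(x,x')\,d\ell\,d\mu(t)\leq CD_n^2.$$
\end{lem}

\begin{proof}
Let $e(t)$ be the inner integral. Fix $n$ and let $F$ be the equation of $Y_{n,t_i}$. For large $i$ it is reduced. Its Weil height is at most $CD_n$ by \eqref{tate}, because $\widehat h_{f_{t_i}}(Y_{n,t_i})\to0$ and the $t_i$ have bounded height.

The discriminant of the binary form $F(ua+vb)$ is a non-zero polynomial in $(a,b)$ of degree $O(D_n^2)$. At a finite place, the logarithm of its Gauss norm is at most $(2D_n-2)\log\|F\|$. At an infinite place, factor the binary form into linear forms. This shows that the mean over unit vectors $a,b$ of the logarithm of the discriminant is at most $(2D_n-2)\log\|F\|+CD_n^2-e$, where $e\geq0$ is the corresponding inner integral. By the product formula, the weighted sum over all places is at least $-CD_n^2$.

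Hence the mean of $e$ over the Galois orbit of $t_i$ is at most $CD_n^2$. Outside a finite set, $e$ is lower semicontinuous, and $\mu$ has no atoms. We conclude by equidistribution.
\end{proof}

\section{From parameter space to phase space}\label{sheets}

Fix a non-principal ultrafilter on the positive integers. For a bounded sequence of numbers, measures or positive currents $a_n$, let $\Av_na_n$ be the limit of $N^{-1}\sum_{n\leq N}a_n$ along this ultrafilter. Put
$$\lambda_n=\frac{\gamma(Y_n)}{D_n}\,\mu,$$
which is a constant multiple of $d^n\mu$.

A \emph{sheet of level $n$} over a ball $B\subset\P^k$ is a holomorphic map $\varphi:B\to\La$ whose graph lies in $Y_n$. By \eqref{naive} there are at most $Cd^nD_n$ of them. For every $t$ they satisfy
\begin{equation}\label{slices}
\sum_\varphi[\varphi=t]\leq[Y_{n,t}].
\end{equation}
By \eqref{zero} and Lemma \ref{hodge}, the measure
$$m_\varphi=\int T_t^{k-1}\wedge[\varphi=t]\,d\lambda_n(t)$$
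is the restriction of $T^k$ to the graph of $\varphi$. Therefore
\begin{equation}\label{similar}
m_\varphi\to\mu_{f_t}\quad\text{when $\varphi$ tends uniformly to the constant $t$.}
\end{equation}

\subsection{Existence of sheets}

\begin{lem}\label{exist}
There are a ball $B^*$, a unit square $Q_0$ in a chart of $\La$, a number $\eta>0$, and sets $\sS_n^*$ of sheets $\varphi:B^*\to Q_0$ of level $n$, such that:
\begin{enumerate}
\item[(i)] $\Av_n\#\sS^*_n/(d^nD_n)>0$;
\item[(ii)] $\diam\varphi(B^*)\to0$ uniformly as $n\to\infty$;
\item[(iii)] $\mu_{f_t}(\frac1{10}B^*)\geq\eta$ for all $t\in\varphi(B^*)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m=T^k|_Z$. Choose a small ball $\Omega$ in the smooth locus of $Z$, with algebraic coordinates $z$, such that $m(\frac12\Omega)>0$. Choose $Q_0\supset\pi(\Omega)$ and a ball $B_0\subset\C^k$ with $\mu_{f_t}(B_0)\geq1/2$ for $t\in Q_0$. Let $\xi_n:Z\to\P^k$ be the second coordinate of $f^n$. We shall choose first a small $r$ and then a large $A$. Consider the submanifold
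$$G_n=\{(Az,\xi_n(z)):z\in\Omega,\ \xi_n(z)\in2B_0\}\subset\C^{2k}.$$

\emph{A ball with little curvature.} Let $\kappa_n$ be the sum of the divisor of $\Jac\xi_n$ and of the pullback of the Fubini-Study form by the Gauss map of $G_n$. The trace of this pullback is a constant times $|\mathrm{II}|^2$, where $\mathrm{II}$ is the second fundamental form. The map $\xi_n$ and the minors of its differential have degree $O(d^n)$. So if $\beta=dd^c|z|^2$, B\'ezout's theorem gives
\begin{equation}\label{bezout}
\int_{G_n}\beta^j\wedge\omega^{k-j}\leq Cd^{(k-j)n},\qquad \int_{G_n}\kappa_n\wedge\beta^j\wedge\omega^{k-1-j}\leq Cd^{(k-j)n},
\end{equation}
with $C$ independent of $A$. Hence the positive closed currents $\Av_nd^{-kn}[G_n]$ and $\sR=\Av_nd^{-kn}\kappa_n\wedge[G_n]$ are annihilated by $\beta$, and their masses are bounded independently of $A$. The first one equals $\int[\{Az\}\times2B_0]\,dm(z)$, since $d^{-kn}\xi_n^*\omega^k\to m$. The second one stays closed when multiplied by a function of $z$.

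A positive closed $(1,1)$-current $S$ on $2B_0$ satisfies
$$\int_{B_0}\|S\|\big(\ov B(b,2r)\big)\,d\mu_{f_t}(b)\leq\frac{Cr^{2k-2}}{|\log r|}\|S\|.$$
Indeed $s^{2-2k}\|S\|(B(b,s))$ increases with $s$, its integral against $ds/s$ is controlled by the value at $b$ of a potential of $S$, and CLN bounds the integral of this potential.

Choose $\eta=\eta(r)$ such that, for each $t\in Q_0$, the points $b\in B_0$ with $\mu_{f_t}(B(b,r/40))\geq2\eta$ have $\mu_{f_t}$-measure at least $1/4$. Apply the last inequality to the projection on $2B_0$ of the part of $\sR$ where $|z-z_1|\leq2r/A$, with $t=\pi(z_1)$. Then integrate over $z_1\in\frac34\Omega$ for Lebesgue measure. We find a point $q_0=(Az_1,b)$, with $b$ as above, such that
\begin{equation}\label{goodball}
a:=m\Big(B\big(z_1,\tfrac r{40A}\big)\Big)>0,\qquad\|\sR\|\big(\ov B(q_0,2r)\big)\leq\frac{Cr^{2k-2}}{|\log r|}\,a.
\end{equation}
Here $C$ is independent of $r$ and $A$. If $A$ is large, then $\mu_{f_{\pi(z)}}(B(b,r/20))\geq\eta$ whenever $|z-z_1|\leq2r/A$.

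\emph{Counting components.} For a.e. $q\in B(q_0,r/10)$, the squared distance to $q$ is a Morse function on $G_n$. Let $n_0(q)$ be the number of its local minima in $B(q_0,r/20)$, and $n_1(q)$ the number of its critical points of index one in $B(q,r)$. At least $n_0(q)-n_1(q)$ components of $G_n\cap B(q,r)$ meet $B(q_0,r/20)$.

A point $x\in G_n$ is critical exactly when $q=x+v$ with $v$ normal to $G_n$ at $x$. As $G_n$ is complex, the Hessian has eigenvalues $1\pm\tau_i$ with $\sum\tau_i^2\leq C|v|^2|\mathrm{II}|^2$. The Jacobian of $(x,v)\mapsto x+v$ is $\prod|1-\tau_i^2|$. At a minimum it is at least $1-\sum\tau_i^2$, a quantity which is negative at the other non-degenerate critical points. At a point of index one it is at most $\sum\tau_i^2$. We integrate over $|v|<r/20$ for $n_0$ and over $|v|<r$ for $n_1$. By the area formula, some $q$ satisfies
$$n_0(q)-n_1(q)\geq c\,r^{-2k}\vol\big(G_n\cap B(q_0,\tfrac r{20})\big)-Cr^{2-2k}\int_{G_n\cap B(q_0,2r)}|\mathrm{II}|^2.$$
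By \eqref{goodball}, if $r$ is small, we get on average at least $ca\,d^{kn}$ components, with $c$ independent of $r$ and $A$.

\emph{Most components are graphs.} We discard the components in which $\Jac\xi_n$ vanishes somewhere in $B(q,3r/4)$. Each of them carries $\kappa_n$-mass at least $cr^{2k-2}$, by Lelong's inequality. So on average there are at most $Ca\,d^{kn}/|\log r|$ of them. We also discard the components whose volume exceeds a large constant, and those on which the trace of $\beta$ has integral greater than $d^{-n/2}$. By \eqref{bezout}, a positive average proportion remains.

By Bishop's theorem, every sequence of remaining components with $n\to\infty$ subconverges to a locally finite union of planes $\{z=\text{const}\}$. Consider the part of a component which is near the plane through one of its points in $B(q_0,r/20)$. For large $n$, this part is a proper unramified covering of $B^*=B(b,r/2)$. So it contains the graph of an inverse branch $\sigma:B^*\to\Omega$ of $\xi_n$, of diameter $o(1)$. Then $\pi\circ\sigma$ is a sheet. The map $f^n:Z\to Y_n$ has degree $d^{(k-1)n}\deg Z/D_n$, and a sheet arises from at most this many branches. This proves the lemma.
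\end{proof}

\subsection{Rescaling}
Given a ball $B$, we fix a continuous function $0\leq\theta\leq1$ which equals $1$ on $\frac12B$ and is positive exactly on $B$. For a non-constant holomorphic $\varphi$, put
$$w_t(\varphi,s)=\int\theta\,T_t^{k-1}\wedge[\varphi=s].$$

\begin{lem}\label{rescale}
There are a ball $B$ with $4B\subset B^*$, subsets $\sS_n\subseteq\sS_n^*$ with $\Av_n\#\sS_n/(d^nD_n)>0$, and collections $\mathcal Q_n$ of at most $Cd^n$ dyadic squares, with the following property. For each $\varphi\in\sS_n$, the set $\varphi(B)$ meets a square of $\mathcal Q_n$ whose side $\rho_\varphi$ satisfies
$$\diam\varphi(B)\geq\rho_\varphi/C,\qquad\diam\varphi(3B)\leq C\rho_\varphi.$$
Moreover $\lambda_n(\varphi(3B))\leq C$ and $\int\theta\,dm_\varphi\geq1/C$.
\end{lem}

\begin{proof}
For $t\in Q_0$ let $Q^j(t)$ be the half-open dyadic square of side $2^{-j}$ containing $t$. Let $j_n(t)$ be the least $j$ with $\mu(Q^j(t))\leq d^{-n}$. By (F1) on a resolution of $Z$, we have $j_n\leq Cn$. Given an integer $l$, call $t$ \emph{$n$-good} if
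$$\mu(Q^{j_n(t)}(t))\geq d^{-n-l}\qquad\text{and}\qquad j_{n+i}(t)\leq j_n(t)+li\ \text{ for all }i\geq1.$$

We claim that $\Av_n\mu\{t\in Q_0\text{ not $n$-good}\}\to0$ as $l\to\infty$. The function $u_j(t)=\log_d\big(\mu(Q^{j-1}(t))/\mu(Q^j(t))\big)$ satisfies $\mu\{u_j>u\}\leq4d^{-u}$. The first condition fails for at most $C+\sum_{j\leq CN}u_j1_{\{u_j>l\}}$ integers $n\leq N$, and the integral of this sum is at most $CNld^{-l}$. The second condition fails for at most $CN/l$ integers $n\leq N$, by the maximal inequality for the increments of $n\mapsto j_n(t)$. This proves the claim.

Let $m'_\varphi\leq m_\varphi$ be the contribution of the $n$-good parameters. By \eqref{slices}, \eqref{similar} and Lemma \ref{exist}, we can fix $l$ such that
\begin{equation}\label{positive}
\Av_n\frac1{d^nD_n}\sum_{\varphi}m'_\varphi\big(\tfrac15B^*\big)>0.
\end{equation}
Let $\mathcal Q_n$ be the set of squares $Q^{j_n(t)}(t)$ with $t$ $n$-good. They are disjoint, so there are at most $d^{n+l}$ of them. Let $F_n$ be the set of their corners.

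By \eqref{slices} and Lelong's inequality, the sums over $\varphi$ of $\lambda_n(\varphi(\frac12B^*))$ and of $\vol(\varphi^{-1}(F_n)\cap\frac12B^*)$ are at most $Cd^nD_n$. So \eqref{positive} survives if we keep only the sheets for which both quantities are below a large constant. The measures $\mu_{f_t}$ give no mass to hypersurfaces. By Bishop's theorem and \eqref{similar}, a thin neighborhood of $\varphi^{-1}(F_n)$ therefore has uniformly small $m_\varphi$-mass in $\frac15B^*$ for large $n$. Cover $\frac15B^*$ by finitely many much smaller balls. We find a ball $B$, with $4B\subset\frac12B^*$, such that \eqref{positive} holds with $\frac12B$ in place of $\frac15B^*$, the sum being over the remaining sheets with $\varphi(4B)\cap F_n=\emptyset$.

Let $\varphi$ be such a sheet and put $\delta=\diam\varphi(B)$. Suppose that $\varphi(B)$ meets $Q\in\mathcal Q_n$, of side $\rho$. Since $\varphi$ omits the corners of $Q$ on $4B$, Schottky's theorem gives $\diam\varphi(3B)\leq C\rho$. In particular $\rho\geq\delta/C$, so the number of such $Q$ is bounded. Jensen's formula and CLN give $w_t(\varphi,t)\leq C\log(C\rho/\delta)$. By the second condition in the definition, the $n$-good points of $Q\cap\varphi(B)$ have $\lambda_n$-measure at most $C(\delta/\rho)^\alpha$, for some $\alpha>0$. So $Q$ contributes at most $C(\delta/\rho)^\alpha\log(C\rho/\delta)$ to $m'_\varphi(\frac12B)$.

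Let $\sS_n$ consist of the sheets to which some $Q$ contributes at least a small constant $c$. They form a positive average proportion, and for this $Q$ we have $\delta\geq\rho/C$.
\end{proof}

\subsection{Limit charts}
Let $C$ be the constant of Lemma \ref{rescale}. A \emph{chart} is a pair $\chi=(\varphi,\nu)$, where $\nu$ is a measure of mass at most $C$ on the Riemann sphere, and $\varphi:3B\to\C$ is holomorphic with
$$0\in\varphi(\ov B),\qquad\diam\varphi(B)\geq1/C,\qquad\diam\varphi(3B)\leq C.$$
Charts form a compact metrizable space $\sK$, on which the weights $w_t(\varphi,s)$ are bounded and continuous.

If $\varphi\in\sS_n$ and $t\in\varphi(B)$, apply the map $\tau\mapsto(\tau-t)/\rho_\varphi$ to $\varphi$ and to $\lambda_n|_{\varphi(3B)}$. This gives a chart $\chi(\varphi,t)$. Put
$$P_{n,t}=\frac1{D_n}\sum_{\varphi\in\sS_n}w_t(\varphi,t)\,\delta_{\chi(\varphi,t)}.$$
This measure on $\sK$ has mass at most $1$ by \eqref{slices}. So there are measures $P_t$ on $\sK$ such that
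\begin{equation}\label{young}
\Av_n\iint H\,dP_{n,t}\,d\mu(t)=\iint H\,dP_t\,d\mu(t)
\end{equation}
for every bounded function $H(t,\chi)$ which is measurable in $t$ and continuous in $\chi$. By Lemma \ref{rescale}, $P_t\neq0$ on a set of positive $\mu$-measure.

For a chart $\chi=(\varphi,\nu)$ and a given $t$, let $O_\chi$ be the open set of $s\in\C$ with $w_t(\varphi,s)>0$. For $s\in O_\chi$ put $\chi_s=(\varphi-s,\nu(\cdot+s))$. We write $\varphi^*\nu=\int[\varphi=s]\,d\nu(s)$.

\begin{pro}\label{charts}
The following hold for $\mu$-a.e. $t$.
\begin{enumerate}
\item[(i)] Every $\chi\in\supp P_t$ satisfies $\varphi^*\nu\wedge T_t^{k-1}=\mu_{f_t}$ on $B$, and $\nu$ has continuous potentials on $O_\chi$.
\item[(ii)] $P_t$ is unchanged if $\chi$ is replaced by $\chi_s$, where $s$ is random with law proportional to $w_t(\varphi,s)\,d\nu(s)$.
\item[(iii)] $\limsup_nP_{n,t}(\sN)\geq P_t(\sN)$ for every open set $\sN\subseteq\sK$.
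\item[(iv)] If $\Av_n1/D_n=0$, then $P_t$-a.e. chart $(\varphi,\nu)$ is a limit of charts $(\varphi',\nu')\in\supp P_t$ such that $\varphi'\neq\varphi$, and $\nu'=\nu$ on $\varphi(2B)$.
\end{enumerate}
\end{pro}

\begin{proof}
The identity in (i) is the limit of \eqref{similar}. Together with (F1), it gives $\nu(D(s,\ep))\leq C\ep^\alpha$ locally on $O_\chi$, so the potentials are continuous.

Under $dP_{n,t}\,d\mu(t)$, the law of $t$ given the sheet $\varphi$ is proportional to $w_t(\varphi,t)\,d\lambda_n(t)$, whose mass is at least $1/C$. Resampling $t$ with this law preserves the measure and moves $t$ by $o(1)$. In the limit we get (ii).

Statement (iii) follows from \eqref{young} and Fatou's lemma, applied to a countable basis of $\sK$ which is stable under finite unions.

We prove (iv). Suppose that two distinct sheets have charts at $t$ whose functions differ by less than $\eta$ on $2B$. By Hurwitz's theorem and the compactness of $\sK$, there is a set of lines of measure at least $c$ on which these functions have zeros at distance $o(1)$ as $\eta\to0$. When $Y_{n,t}$ is reduced, these zeros are distinct on almost every line. Lemma \ref{repulsion} therefore gives
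$$\int(P_{n,t}\otimes P_{n,t})\Big\{\sup_{2B}|\varphi-\varphi'|<\eta\Big\}\,d\mu(t)\leq o(1)+\frac C{D_n}\qquad(\eta\to0),$$
uniformly in $n$. Consider the law of the pair $(t,P_{n,t})$ under $\mu$, and apply $\Av_n$ to it. For almost every pair $(t,q)$ in the limit, $\supp q\subseteq\supp P_t$ and $(q\otimes q)\{\varphi=\varphi'\}=0$. So every $(\varphi,\nu)\in\supp q$ is a limit of charts $(\varphi',\nu')\in\supp q$ with $\varphi'\neq\varphi$.

Any two charts of $\supp q$ are limits of charts of sheets with the same level and the same parameter. It remains to see that these sheets have the same scale, since then $\nu'=\nu$ on $\varphi(3B)\cap\varphi'(3B)$. By (i) and (ii), we may assume that $0\in\supp\nu$ and $\nu(\{0\})=0$. Choose a small $a$ with $\nu(\ov D(0,a/2))<\nu(D(0,a))$. Different scales differ by a factor at least $2$, and would give
$$\nu'(D(0,a))\leq\nu(\ov D(0,a/2))\quad\text{or}\quad\nu(D(0,a))\leq\nu'(\ov D(0,a/2)).$$
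Both inequalities fail when $\nu'$ is close to $\nu$.
\end{proof}

\section{Intersections of sheets}\label{inter}

We now extend Proposition \ref{charts}(i) to the common zero sets of several charts.

\begin{pro}\label{leaf}
Let $j\geq1$ and $l_1,\dots,l_j\geq0$. Let $X'$ be $X$ or one of the $Y_m$. For $\mu$-a.e. $t$ and $P_t^{\otimes j}$-a.e. tuple of charts $(\varphi_i,\nu_i)$, the following holds.

Put $\psi_i=\varphi_i\circ f_t^{l_i}$ on $f_t^{-l_i}(B)$. Let $F$ be the set of smooth points of $X'_t$ at which $\psi_1,\dots,\psi_j$ are defined, have independent differentials on $X'_t$, and satisfy $\psi_2=\dots=\psi_j=0$. It is a manifold of dimension $p=\dim X'-j$, and
$$T_t^p=c\,\psi_1^*\nu_1\wedge T_t^{p-1}\quad\text{on }F,$$
where $c$ is locally constant and $0<c<\infty$.
\end{pro}

\begin{proof}
\emph{Localization.} By second countability, we may work with a small open set $\sN$ of tuples $(t,\chi_1,\dots,\chi_j)$ and a small ball $W\subset\P^k$. We may assume that, on $\ov\sN$, the manifold $F$ passes near the center of $W$, the $\psi_i$ are uniformly independent near $\ov W$, and all the intersections below are connected graphs. For $A>1$ put
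$$\Delta_A=\min_{1/A\leq c\leq A}\ \sup_\alpha\int_F\alpha\,\big(T_t^p-c\,\psi_1^*\nu_1\wedge T_t^{p-1}\big),$$
where $\alpha$ runs over the test functions on $W$ of $C^1$-norm at most $1$. This function is continuous on $\sN$. It suffices to show that, for all $\delta>0$, the open set $\{\Delta_A>\delta\}$ has measure at most $C/A$ for $dP_t^{\otimes j}\,d\mu(t)$, with $C$ independent of $A$ and $\delta$.

By \eqref{young}, this product measure is obtained from $dP_{n_1,t}\cdots dP_{n_j,t}\,d\mu(t)$ by applying $\Av_{n_1}$, then $\Av_{n_2}$, and so on. So we may assume that $n_1\gg n_2\gg\dots\gg n_j\gg1$. Put
$$D=D_{n_1}\cdots D_{n_j},\qquad N=d^{n_1}D.$$
Call a tuple of sheets in $\sS_{n_1}\times\dots\times\sS_{n_j}$ \emph{bad} if its charts at some $t$ give a point of $\{\Delta_A>\delta\}$. Each tuple has total weight at most $C/N$. We shall show that, apart from a set of negligible weight, there are at most $CN/A$ bad tuples.

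\emph{The piece attached to a bad tuple.} Let $(\varphi_1,\dots,\varphi_j)$ be a bad tuple of sheets. For $x\in W$, the equation $\tau=\varphi_i(f_\tau^{l_i}(x))$ has a unique solution $\tau=\widetilde\varphi_i(x)$ near $t$, and $(\widetilde\varphi_i-t)/\rho_{\varphi_i}=\psi_i+o(1)$. The graph of $\widetilde\varphi_i$ lies in the divisor $W_i=(f^{l_i})^*Y_{n_i}$. Let $\Pi_i$ be the intersection of the first $i$ graphs, and let $\Pi=\Pi_j\cap X'$ be the \emph{piece} of the tuple.

For $i\geq2$ we have $\rho_{\varphi_1}/\rho_{\varphi_i}\to0$. So $\Pi$ is close to $\{t\}\times(F\cap W)$, and $(\pi-t)/\rho_{\varphi_1}$ is close to $\psi_1$ on it. Hence for each $c\in[1/A,A]$ there is a test function $\alpha$ as above with
\begin{equation}\label{badpiece}
\int_\Pi\alpha\,\big(T^p-c\,T^{p-1}\wedge\pi^*\lambda_{n_1}\big)\geq\delta/2.
\end{equation}

\emph{A small cycle containing the pieces.} If $X'\neq X$, add $W_{j+1}=X'$ to the list of divisors. All the $W_i$ have $h(W_i)=0$ by \eqref{zero}. Put $V_1=W_1$. To obtain $V_i$, remove from $V_{i-1}$ the components lying in a set $\sE_i$ given by Lemma \ref{smallint} for $W_i$, intersect with $W_i$, and keep the horizontal part. Let $V$ be the last cycle.

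Let $\ep>0$. We choose the parameters in Lemma \ref{smallint} in decreasing order of $i$, each small compared with the constants already obtained. Then $\sE_i$ does not depend on $n_1,\dots,n_{i-1}$, and
\begin{equation}\label{cycle}
\deg V\leq CD,\qquad\gamma(V)\leq CN,\qquad h(V)\leq\ep D.
\end{equation}
The first two bounds follow from \eqref{naive}, \eqref{zero} and B\'ezout's theorem on $\ov\La\times\P^k$, where $\ov\La$ is the smooth completion of $\La$.

The tuples with $\Pi_{i-1}\subseteq\sE_i$ for some $i$ have negligible weight. Indeed, as $n_1,\dots,n_{i-1}\to\infty$, their charts approach the closed set on which
$$W\cap\{\psi_2=\dots=\psi_{i-1}=0\}\subseteq\sE_{i,t}.$$
For all but finitely many $t$, the level sets of $(\psi_2,\dots,\psi_{i-1})$ which have a component in $\sE_{i,t}$ correspond to values in a countable union of proper analytic sets. A product of measures without atoms gives no mass to such a union. So the closed set is null, by Proposition \ref{charts}(i) and (ii). For the remaining bad tuples, induction on $i$ gives the inequality of currents $\sum[\Pi]\leq[V]$.

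\emph{Counting the pieces.} Let $V'$ be a component of $V$, of multiplicity $e$. Let $b(V')$ be the number of remaining bad tuples whose piece lies in $V'$. These pieces lift to smooth open subsets of the normalization of $V'$, and at most $e$ of them overlap at any point. Define $c$ by $\gamma(V')/\deg V'=c\,\lambda_{n_1}(\La)$.

Suppose that $c<1/A$. Each piece has $\int_\Pi\omega^p\geq1/C$. By \eqref{naive},
$$b(V')\leq Ce\,(d^{n_1}/A+1)\deg V'.$$

Suppose that $c>A$. Dilate by a large constant each square of $\mathcal Q_{n_1}$ attached to a sheet. Let $\lambda'$ be the sum of the area measures on the dilated squares, each normalized to have mass one. Then $\lambda'$ has mass at most $Cd^{n_1}$. Since $d\psi_1$ does not vanish on $F$, each piece has $\int_\Pi\omega^{p-1}\wedge\pi^*\lambda'\geq1/C$. Hence
$$b(V')\leq Ce\,d^{n_1}\deg V'\leq Ce\,\gamma(V')/A.$$

Suppose that $1/A\leq c\leq A$. On the normalization of $V'$, add up the functions given by \eqref{badpiece}, each extended by zero outside its piece. By CLN and the bound on overlaps, the sum $\alpha$ satisfies $\int d\alpha\wedge d^c\alpha\wedge T^{p-1}\leq Ce\,b(V')$. Lemma \ref{hodge} gives
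$$b(V')\leq CA\delta^{-2}d^{n_1}e\,h(V').$$

Summing over $V'$ and using \eqref{cycle}, we find at most $CN(1/A+d^{-n_1}+A\delta^{-2}\ep)$ remaining bad tuples. As $\ep$ is arbitrary, this concludes the proof.
\end{proof}

\section{Local symmetries of the Green measure}\label{rigid}

\subsection{Flat measures}
Let $\nu,\nu'$ be measures without atoms on domains of $\C$. A \emph{similarity} from $\nu$ to $\nu'$ is a biholomorphic map $\sigma$, defined on a domain meeting $\supp\nu$, such that $\sigma^*\nu'=c\nu$ for some $c>0$. If $\nu'=\nu$, we call it a \emph{symmetry}. We say that $\nu$ is \emph{flat} in the following two cases:
\begin{itemize}
\item $\nu$ is a multiple of the area measure;
\item $\nu$ is locally invariant under real translations, and there is no open set on which it has a positive continuous density.
\end{itemize}

\begin{lem}\label{flataffine}
A similarity between flat measures is affine.
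\end{lem}

\begin{proof}
If one of the measures is a multiple of the area, so is the other, and $|\sigma'|$ is constant. Otherwise, $\nu$ is invariant under real translations and under the real flow of $u\,\partial/\partial w$, where $u=1/\sigma'$. Near a point of $\supp\nu$ at which $u$ is not real, the two flows are transverse, so $\nu$ would have a positive smooth density. Hence $u$ is real on $\supp\nu$, which is a union of horizontal segments. If $u$ is not constant, then $\supp\nu$ is locally a single segment. Both measures are then locally multiples of the length on a horizontal segment, and $\sigma'$ is constant on it.
\end{proof}

The rescaling argument in the next proof is due to Levin \cite{Le}.

\begin{lem}\label{levin}
Let $\nu\neq0$ be a measure without atoms on a disk. Assume that the repelling fixed points of symmetries are dense in $\supp\nu$, and that the identity is a locally uniform limit of symmetries $\tau_j\neq\mathrm{id}$. Then $\nu$ is flat in some holomorphic coordinate near some point of its support.
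\end{lem}

\begin{proof}
Take a repelling fixed point in $\supp\nu$ and a linearizing coordinate $w$ centered there. Extend $\nu$ to $\C$ so that $w\mapsto\lambda w$, with $|\lambda|>1$, is a symmetry. The factors of the $\tau_j$ tend to $1$.

Suppose that $\tau_j(0)\neq0$ for infinitely many $j$. Given $\ep>0$, choose $m_j$ with $\ep\leq|\lambda^{m_j}\tau_j(0)|\leq|\lambda|\ep$. The maps $\lambda^{m_j}\tau_j(\lambda^{-m_j}w)$ subconverge to a translation of this size which preserves $\nu$. So the closed group of translations preserving $\nu$ is not discrete, and it contains a real line.

Suppose now that $\tau_j(0)=0$ for all large $j$. We claim that $\nu$ has a non-trivial local flow of symmetries near $0$. Letting $m\to\infty$ in $\lambda^m\tau_j(\lambda^{-m}w)$ shows that $w\mapsto\tau_j'(0)w$ is a symmetry, with the same factor as $\tau_j$. If $\tau'_j(0)\neq1$ for infinitely many $j$, the closed group of linear symmetries is not discrete, and the claim follows. Otherwise some $\tau_j$ has the form $w+aw^{e+1}+\cdots$ with $a\neq0$, and has factor $1$. Take $m\to\infty$ with $(\lambda/|\lambda|)^{me}\to1$. The iterates of order $\lfloor u|\lambda|^{me}\rfloor$ of $\lambda^m\tau_j(\lambda^{-m}w)$ converge to the time $u$ flow of $aw^{e+1}\partial/\partial w$. This proves the claim. The flow moves some other repelling fixed point in $\supp\nu$, and the previous paragraph applies at that point.

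So $\nu$ is invariant under real translations in some local coordinate. If it has a positive continuous density on some open set, linearize a symmetry at a repelling fixed point in this set. In that coordinate the density is constant.
\end{proof}

\subsection{Frames}
From now until the end of this section we assume that
$$\Av_n1/D_n=0,$$
and we seek a contradiction. Fix $t$ such that $P_t\neq0$, all the $Y_{n,t}$ are reduced and irreducible, and Propositions \ref{charts} and \ref{leaf} hold for all choices of the data. Write $g=f_t$, $T=T_t$, $J=\supp\mu_g$ and $\sC=\supp P_t$.

Draw independent charts $\chi_1,\chi_2,\dots$ with law proportional to $P_t$. Almost surely, every tail of the sequence is dense in $\sC$, every term satisfies Proposition \ref{charts}(iv), and every tuple with distinct indices satisfies Proposition \ref{leaf}. By Proposition \ref{charts}(ii), Proposition \ref{leaf} also holds on the level sets $\{\psi_i=s_i,\ i\geq2\}$ for almost all $(s_i)\in\prod_{i\geq2}O_{\chi_i}$ with respect to $\bigotimes_{i\geq2}\nu_i$. We fix such a sequence.

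An \emph{admissible function} is a function $\psi=\varphi\circ g^l$ on $g^{-l}(B)$, where $l\geq0$ and $\chi=(\varphi,\nu)\in\sC$. It comes with the measure $\nu_\psi=\nu$. Its \emph{domain} is $g^{-l}(B\cap\varphi^{-1}(O_\chi))$. By Proposition \ref{charts}(i), the domain has full $\mu_g$-measure in $g^{-l}(B)$, and $\psi$ maps $J$ into $\supp\nu_\psi$. If $\chi=\chi_a$, we say that $\psi$ has \emph{index} $a$.

\begin{lem}\label{wedge}
Let $\psi_1,\dots,\psi_j$ have distinct indices and measures $\nu_1,\dots,\nu_j$. Let $V$ be $\P^k$ or some $Y_{m,t}$, and put $e=\dim V$. Consider the smooth points of $V$ which lie in all the domains and at which the $\psi_i|_V$ have independent differentials. On this open set,
$$\psi_1^*\nu_1\wedge\dots\wedge\psi_j^*\nu_j\wedge T^{e-j}=\delta\,T^e,$$
where $\delta>0$ almost everywhere. Locally, $\delta$ agrees almost everywhere with a function of any $j-1$ of the $\psi_i$.
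\end{lem}

\begin{proof}
Integrate Proposition \ref{leaf} over the level sets of $(\psi_2,\dots,\psi_j)$. Locally, the left side is a positive function of $(\psi_2,\dots,\psi_j)$ times $\psi_2^*\nu_2\wedge\dots\wedge\psi_j^*\nu_j\wedge T^{e-j+1}$. We conclude by induction on $j$ and by symmetry.
\end{proof}

Let $r\geq1$ be the largest number of admissible functions with independent differentials at a point of $J$. A \emph{frame} is a tuple $\Theta=(\psi_1,\dots,\psi_r)$ of admissible functions with distinct indices. We put
$$\nu_\Theta=\nu_1\otimes\dots\otimes\nu_r,\qquad\Sigma=\psi_1^*\nu_1\wedge\dots\wedge\psi_r^*\nu_r.$$
A \emph{box} for $\Theta$ is an open set $U$ which meets $J$ and has the following properties:
\begin{itemize}
\item $\ov U$ lies in the domains of the $\psi_i$;
\item $\Theta$ is part of a coordinate system near $\ov U$ in which $U$ is a polydisk;
\item $T^{k-r}$ has positive mass on every fiber of $\Theta|_U$.
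\end{itemize}
A point at which $\Theta$ is a submersion is \emph{charged} if it lies in the support of the restriction of $T^{k-r}$ to its fiber. The mass of a fiber is lower semicontinuous. So a charged point of $J$ in the domains has arbitrarily small neighborhoods which are boxes. By Lemma \ref{wedge}, this applies to $\mu_g$-a.e. point at which $\Theta$ is a submersion. Since the tails of $(\chi_a)$ are dense and $\mu_g$ is ergodic, some frame has a box contained in $B$.

Let $U$ be a box. The measure $\Theta_*(\mu_g|_U)$ is equivalent to the product measure $\nu_\Theta$ on $\Theta(U)$. The density in Lemma \ref{wedge} is independent of each coordinate, so it is constant:
\begin{equation}\label{box}
\Sigma\wedge T^{k-r}=c\,\mu_g\quad\text{on }U,\qquad c>0.
\end{equation}
If an admissible function $\psi$ is defined on $U$, then $d\psi\wedge d\psi_1\wedge\dots\wedge d\psi_r$ vanishes on $J\cap U$ by the choice of $r$. It therefore vanishes on $U$, and
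\begin{equation}\label{factor}
\psi=\sigma\circ\Theta\quad\text{for some holomorphic function $\sigma$ on $\Theta(U)$.}
\end{equation}

\begin{lem}\label{transition}
In \eqref{factor}, assume that $\ov U$ lies in the domain of $\psi$ and that $\partial\sigma/\partial s_i$ does not vanish. Fix the other variables at a point $s'$ of the support of $\bigotimes_{j\neq i}\nu_j$. Then $s_i\mapsto\sigma(s_i,s')$ is a similarity from $\nu_i$ to $\nu_\psi$.
\end{lem}

\begin{proof}
Suppose first that $\psi$ has an index which does not occur in $\Theta$. For almost every $s'$, consider the level set of $(\psi_j)_{j\neq i}$ in $U$. By Proposition \ref{leaf}, both $\psi^*\nu_\psi\wedge T^{k-r}$ and $\psi_i^*\nu_i\wedge T^{k-r}$ are positive multiples of $T^{k-r+1}$ on it. All fibers of $\Theta$ have positive mass, so $\sigma(\cdot,s')^*\nu_\psi$ and $\nu_i$ are linearly dependent.

Linear dependence passes to the limit, in $s'$ and in the chart. So it holds for all $s'$ and $\psi$ as in the statement. Finally, both measures are non-zero: each fiber over $\supp\nu_\Theta$ meets $J$ by \eqref{box}, and $\psi$ maps $J$ into $\supp\nu_\psi$.
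\end{proof}

\subsection{The transverse affine structure}
We may compose each $\psi_i$ with a local biholomorphism of $\C$ and transport $\nu_i$ accordingly. This does not affect the statements above.

\begin{lem}\label{flatten}
Every box contains a smaller box on which, after such a change of coordinates, all the $\nu_i$ are flat.
\end{lem}

\begin{proof}
We check the hypotheses of Lemma \ref{levin} for $\nu_i$ on the disk $\psi_i(U)$.

By Proposition \ref{charts}(iv), $\psi_i$ is a limit of admissible functions $\psi\neq\psi_i$ whose measures agree with $\nu_i$ near $\psi_i(\ov U)$. Their domains eventually contain $\ov U$. Write $\psi=\sigma\circ\Theta$. The support of $\bigotimes_{j\neq i}\nu_j$ lies in no proper analytic set, so it contains a point $s'$ with $\sigma(\cdot,s')\neq\mathrm{id}$. By Lemma \ref{transition}, we get non-trivial symmetries of $\nu_i$ tending to the identity.

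Now let $x\in U$ be $\mu_g$-typical and let $U_x\subset U$ be a small box around $x$. By (F4), some $g^n$ has an inverse branch $h:U_x\to U_x$ with a fixed point $x_0\in J$ close to $x$, and with $Dh(x_0)$ as small as we like. Near $x_0$ we have $\Theta\circ g^n=\sigma\circ\Theta$ with $\sigma=(\sigma_1,\dots,\sigma_r)$ invertible. By analytic continuation, $h$ maps fibers of $\Theta|_{U_x}$ into fibers. Its iterates contract the fiber through $x_0$ to $x_0$, so $x_0$ is charged.

Let $M$ be the differential of $\sigma$ at $\Theta(x_0)$. We may assume that $\|M^{-1}\|<1/(2r)$. Then $M$ stays invertible when its entries of modulus at most $2$ are replaced by zero. So there is a permutation $\varsigma$ with $|\partial\sigma_{\varsigma(i)}/\partial s_i|>2$ at $\Theta(x_0)$ for all $i$. Apply Lemma \ref{transition} in a small box around $x_0$. It gives expanding similarities from $\nu_i$ to $\nu_{\varsigma(i)}$ which send $\psi_i(x_0)$ to $\psi_{\varsigma(i)}(x_0)$. Composing them along the cycles of $\varsigma$, we see that each $\psi_i(x_0)$ is a repelling fixed point of a symmetry of $\nu_i$. By \eqref{box}, these points are dense in $\supp\nu_i\cap\psi_i(U)$.

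Lemma \ref{levin} gives a disk for each $i$. The part of $U$ above the product of these disks is the required box.
\end{proof}

\begin{lem}\label{affine}
There are a frame $\Theta$, with coordinates changed as above, and a box $U\subset B$ with the following property. For every $n\geq0$, near each point of $J\cap U\cap g^{-n}(U)$ we have $\Theta\circ g^n=A\circ\Theta$ for some affine automorphism $A$ of $\C^r$.
\end{lem}

\begin{proof}
Take a frame $\Theta$ with a box in $B$, and approximate it by a frame $\Theta'$ with new indices. Applying Lemma \ref{flatten} twice, we find a box $U$ for $\Theta$, contained in a box for $\Theta'$, such that the measures of both frames are flat.

Let $\psi$ be a component of $\Theta\circ g^n$, and write $\psi=\sigma\circ\Theta'$ near the given point. It suffices to prove that $\sigma$ is affine. Indeed, this includes the case $n=0$, and $A$ is invertible because $g^n$ is open.

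Suppose that $\partial\sigma/\partial s_i\not\equiv0$. Move to a nearby $\mu_g$-typical point at which it does not vanish. By Lemmas \ref{transition} and \ref{flataffine}, $\partial^2\sigma/\partial s_i^2$ vanishes on $\supp\nu_{\Theta'}$ near this point, hence identically. So $\sigma$ is a polynomial of degree at most one in each variable. Write $\sigma=a(s')s_i+b(s')$.

If $a\not\equiv0$, replacing the $i$-th component of $\Theta'$ by $\psi$ gives another frame with flat measures. The same argument shows that $s_i=(\psi-b(s'))/a(s')$ is a polynomial in $(\psi,s')$. Hence $a$ is constant. As this holds for every $i$, the function $\sigma$ is affine.
\end{proof}

We fix this frame and this box. The hypersurfaces $Y_{n,t}$ are not contained in $J$, so we need to extend Lemma \ref{affine} away from $J$.

\begin{lem}\label{gluing}
Near every point of $U\cap g^{-n}(U)$ we have $\Theta\circ g^n=A\circ\Theta$ for some affine automorphism $A$. Moreover $(g^n)^*\Sigma=d^{rn}\Sigma$ on $U\cap g^{-n}(U)$.
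\end{lem}

\begin{proof}
Let $\mathcal G$ be the grand orbit of the critical set, a countable union of hypersurfaces. Let $V$ be a component of $U\cap g^{-n}(U)$, and let $W\supseteq V$ be the component of $g^{-n}(U)$ containing it. Then $g^n(W)=U$. Choose $z_1\in J\cap U$, $z_2\in J\cap W$, $z_3\in U$ and $z_4\in W$, all outside $\mathcal G$.

We claim that we can join a point $z\in V$ to $z_1,z_3$ by paths in $U$, and to $z_2,z_4$ by paths in $W$, in such a way that the four paths have lifts by some $g^l$ which start at a common point and lie in $U$. Take the balls around the $z_i$ given by (F3), with $\ep=\mu_g(U)/10$. Since $\int\omega\wedge(g^l)^*\omega^{k-1}=d^{(k-1)l}$, the mean of $\|Dg^{-l}\|$ over the $d^{kl}$ local inverse branches has $L^2$-norm $O(d^{-l/2})$. So for almost every polygonal path, the mean length of its lifts tends to $0$. Join a generic $z\in V$ to the four balls by such paths, and continue to the $z_i$ inside the balls. For a proportion at least $1-4\ep-o(1)$ of the preimages of $z$, all four lifts have diameter $o(1)$. The claim now follows from (F2).

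Let $y_i\in U$ be the endpoints of the lifts. The points $y_1,y_2$ lie in $J$. By Lemma \ref{affine} and analytic continuation, there are affine automorphisms $A_1,A_2$ such that $\Theta\circ g^l=A_1\circ\Theta$ along the lifts ending at $y_1,y_3$, and $\Theta\circ g^{n+l}=A_2\circ\Theta$ along the other two. So $\Theta\circ g^n=A\circ\Theta$ on $V$, with $A=A_2A_1^{-1}$.

It remains to show that $A^*\nu_\Theta=d^{rn}\nu_\Theta$ on $\Theta(V)$. Let $s\in\Theta(V)$ be such that the fibers over $s$ and $As$ are not contained in $\mathcal G$. The other values lie in a countable union of proper analytic sets, which is null for both measures. The mass of a fiber is not carried by proper analytic subsets. So we can choose $z_3$ and $z_4$ above such that $z_3$ is a charged point over $s$ and $g^n(z_4)$ is a charged point over $As$. Then $y_3$ and $y_4$ are charged, and
$$\Theta(y_3)=A_1^{-1}s=A_2^{-1}As=\Theta(y_4).$$
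Pulling back \eqref{box} gives $(g^l)^*\Sigma\wedge T^{k-r}=d^{rl}\Sigma\wedge T^{k-r}$ near $y_3$. As $y_3$ is charged, $A_1^*\nu_\Theta=d^{rl}\nu_\Theta$ near $\Theta(y_3)$. In the same way $A_2^*\nu_\Theta=d^{r(n+l)}\nu_\Theta$ near this point. Hence $A^*\nu_\Theta=d^{rn}\nu_\Theta$ near $s$.
\end{proof}

\subsection{Bounded degrees}

\begin{proof}[Proof of Theorem \ref{bounded}]
If the theorem fails, then $\Av_n1/D_n=0$, and the results above apply.

We first show that, for $n\geq1$, the restriction of $\Theta$ to $Y_{n,t}\cap U$ is a submersion outside a nowhere dense analytic subset. Let $z\in Z_t$ be a general point with $g^n(z)\in U$. As $D_n$ is unbounded, $Z_t$ lies in no proper invariant algebraic set. By (F2), $z=g^l(y)$ for some $y\in U$. By Lemma \ref{gluing}, $\Theta\circ g^{n+l}$ is a submersion at $y$, so $\Theta\circ g^n$ is a submersion at $z$. Since $Z_t$ is \emph{critical}, the image of $Dg^n(z)$ is the tangent space of $Y_{n,t}$. This proves the assertion. Some $Y_{n,t}$ with $n\geq1$ meets $U$ by Proposition \ref{charts}(i)--(iii), so $r\leq k-1$.

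By Lemma \ref{wedge}, we have
$$\Sigma\wedge T^{k-1-r}=\delta_nT^{k-1}\quad\text{on }Y_{n,t}\cap U,$$
with $\delta_n>0$ almost everywhere. The probability measures $m_n=D_n^{-1}T^{k-1}\wedge[Y_{n,t}]$ satisfy $m_n=g^n_*m_0$. By Lemma \ref{gluing}, $\delta_{n+l}\circ g^l=\delta_n$ almost everywhere on $Y_{n,t}\cap U\cap g^{-l}(U)$. So there is a single measurable function $\delta>0$ on $Z_t$ such that $\delta_n(g^n(z))=\delta(z)$ for $m_0$-a.e. $z$ with $g^n(z)\in U$. Consequently, for each $c>0$ there is $c'>0$, independent of $n$, such that every measure $m'\leq m_n|_U$ satisfies
\begin{equation}\label{lower}
m'(U)\geq c\quad\Longrightarrow\quad\int\delta_n\,dm'\geq c'.
\end{equation}

Let $0\leq\theta_1\leq1$ be a test function on $U$ with $\int\theta_1\,d\mu_g>0$. By Proposition \ref{charts}(i) and (ii), for some $\eta>0$ the compact set
$$\mathcal A=\Big\{(\varphi,\nu)\in\sC:\int\theta_1T^{k-1}\wedge[\varphi=0]\geq\eta\Big\}$$
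has positive $P_t$-measure. Apply Proposition \ref{charts}(iii) to shrinking neighborhoods of $\mathcal A$. Along a sequence of levels $n$, we find $\lceil D_n/C\rceil$ sheets whose charts at $t$ tend uniformly to $\mathcal A$. Let $\Gamma_n=D_n^{-1}\sum[\varphi=t]$, the sum being over these sheets. By \eqref{slices}, we can apply \eqref{lower} to $m'=\theta_1T^{k-1}\wedge\Gamma_n$. We get
\begin{equation}\label{contra}
\int\theta_1\,\Sigma\wedge T^{k-1-r}\wedge\Gamma_n\geq c'.
\end{equation}

On the other hand, if $(\varphi,\nu)\in\sC$, then by \eqref{factor} the set $\{\varphi=0\}\cap U$ is the preimage under $\Theta$ of a hypersurface of $\C^r$. So $\Sigma\wedge[\varphi=0]=0$, for dimension reasons. The factors of $\Sigma$ and the current $T$ have continuous potentials. Hence the left side of \eqref{contra} tends to $0$, which is a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{final}

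We now allow $k\geq1$ and work over $\KK$. Let $\sP_D$ be the projective space of effective divisors of degree $D$ on $\P^k$. The map $f_*:\sP_D\to\sP_{d^{k-1}D}$ is a finite morphism, given by forms of degree $d^k$. Multiplication by $e$ is a closed embedding $\sP_D\to\sP_{eD}$, given by forms of degree $e$.

\begin{pro}\label{quotient}
Let $Z$ be a critical component which is not preperiodic. Assume that $Y_n=f^n(Z)$ has bounded degree for $n$ in a set of positive upper density. Then the conclusion of Theorem \ref{structure} holds.
\end{pro}

\begin{proof}
Choose an irreducible closed subset $\sY$ of some $\sP_D$, of least possible dimension, such that $N=\{n:Y_n\in\sY\}$ has positive upper density. The $Y_n$ are distinct, so $\dim\sY\geq1$. The general member of $\sY$ is integral.

For each $l$, write $f^l_*\sY=e_l\sY_l$, where the general member of $\sY_l$ is integral. By minimality, $Y_{n+l}\in\sY_l$ for all $n\in N$ outside a set of density zero. Two of the translates $N+l$ meet in a set of positive upper density. By minimality again, $\sY_l=\sY_{l+p}$ for some $l$ and some $p\geq1$. Replace $\sY$ by $\sY_l$. We get a morphism $R:\sY\to\sY$ with
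$$f^p_*H=d^{(k-1)p}R(H),\qquad R^*O(1)\equiv O(d^p).$$

The incidence variety $\{(H,x):H\in\sY,\ x\in H\}$ dominates $\P^k$. The map $(R,f^p)$ acts on it with degree $d^{p(\dim\sY+k-1)}$. A general point $(H',x')$ has at most $d^{pk}$ preimages $(H,x)$. Indeed, $x$ is a preimage of $x'$, and $H$ is the only component of $f^{-p}(H')$ through $x$. Hence $\dim\sY=1$.

Lift $R$ to the normalization of $\sY$, and write $H_y$ for the divisor attached to a point $y$ of it. Comparing degrees gives $(f^p)^*H_y=\sum_{R(y')=y}H_{y'}$ for general $y$. By continuity this holds for all $y$, with multiplicities. Choose $l\geq1$ and $a$ with $Y_l=H_a$. The point $a$ is not preperiodic. So for large $j$, the set $R^{-j}(a)$ avoids the finitely many points at which $H_y$ is not integral or $y\mapsto H_y$ is not injective. But $(f^{jp})^*H_a$ is not reduced, because $(f^l)^*Y_l\geq2Z$. Therefore $a$ is a critical value of $R^j$. It follows that the curve is $\P^1$ and that $R$ is not PCF.
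\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
An active component is not preperiodic, by \eqref{zero}. Apply Theorem \ref{bounded}, which is trivial for $k=1$, and Proposition \ref{quotient}.
\end{proof}

\begin{rem}\label{compare}
After a finite base change and shrinking $\La$, the pair $(R,a)$ of Proposition \ref{quotient} is a family of rational maps with a marked point. Let $\kappa$ be the degree of $y\mapsto H_y$. The function $y\mapsto\widehat h_{f_t}(H_y)$ is a Weil height of degree $\kappa$, and $R_t$ multiplies it by $d^p$. So it equals $\kappa\,\widehat h_{R_t}$. The same holds over the function field. Hence $\widehat h_{f_t}(Z_t)$ is a fixed positive multiple of $\widehat h_{R_t}(a(t))$, and $a$ is active if and only if $Z$ is.
\end{rem}

\begin{lem}\label{related}
Let $Z,Z'$ be dynamically related and not preperiodic. Then the pairs $(Y_n,Y'_n)=(f^n(Z),f^n(Z'))$ have bounded degrees. Their Zariski closure in the product of the spaces of divisors has dimension one, and its first projection is finite.
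\end{lem}

\begin{proof}
Let $\Phi(x,x')$ be a non-zero form vanishing on all the $Y_n\times Y'_n$. The $Y_n$ are distinct, so for large $n$ a general $x\in Y_n$ has $\Phi(x,\cdot)\neq0$. Then $Y'_n$ is a component of $\{\Phi(x,\cdot)=0\}$, so its degree is bounded. The same holds for $Y_n$.

Suppose that a component of the closure has dimension at least two. Let $(H,H')$ be a general point of it, and $x$ a general point of $H$. The pairs whose first member contains $x$ form a set of positive dimension at $(H,H')$. Near this point the second member is constant on that set, because it is a component of $\{\Phi(x,\cdot)=0\}$. So the first member varies, and $\Phi$ vanishes on $\P^k\times H'$. Only finitely many $H'$ have this property, whereas the $Y'_n$ are distinct. This is a contradiction. Finally, the first projection contracts no curve of the closure, because the $Y_n$ are distinct.
\end{proof}

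\begin{lem}\label{passive}
If $Z$ is passive and $Z_{t_0}$ is preperiodic for some $t_0\in\La(\C)$, then $Z$ is preperiodic.
\end{lem}

\begin{proof}
This is clear if $t_0$ is not algebraic. Otherwise, consider the place $t_0$ of $\Qb(\La)$, with uniformizer $u$. The map $f$ has good reduction there. Let $\Phi$ be a reduced equation of the hypersurface $\bigcup_nf_{t_0}^n(Z_{t_0})$, and represent points by vectors of norm one. The equation of $Z_{t_0}$ divides some power $\Phi^e$, so $|\Phi|\leq|u|^{1/e}$ on $Z$. Since $\Phi$ divides $\Phi\circ f_{t_0}$, we have $|\Phi\circ f|\leq\max(|\Phi|,|u|)$. Hence $|\Phi|\leq|u|^{1/e}<1$ on every $f^n(Z)$.

Each $f^n(Z)$ has canonical height zero over $\Qb(\La)$. By the fundamental inequality over function fields \cite{Gu}, its points of height less than any given $\ep>0$ are Zariski dense in it. If $Z$ is not preperiodic, we obtain a generic sequence in $\P^k(\KK)$ whose heights tend to zero, and $|\Phi|\leq|u|^{1/e}$ on all their conjugates. By \cite{Fa}, the conjugates equidistribute at $t_0$ to the Dirac mass at the Gauss point. This is impossible, since $|\Phi|=1$ at that point.
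\end{proof}

We use the following case of \cite[Theorem 1.4]{JX2}.

\begin{thm}[Ji-Xie]\label{split}
Let $R,R'$ be families of rational maps of the same degree at least $2$ over a curve, with active marked points $a,a'$, all defined over $\Qb$. Assume that neither generic fiber is a Latt\`es map or semiconjugate to a monomial map. If $\widehat h_{R_t}(a(t))+\widehat h_{R'_t}(a'(t))$ tends to zero along a sequence of distinct parameters, then the orbit of $(a,a')$ under $R\times R'$ lies in a curve of $\P^1_\KK\times\P^1_\KK$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{bogo}]
Assume (i). As $Z$ is not preperiodic, the parameters in (i) are algebraic. Both heights vanish at them, so (iii) holds.

Assume (iii). Theorem \ref{structure} gives data $(l,p,H,R,a)$ for $Z$ and $(l',p',H',R',a')$ for $Z'$. Passing to iterates, we may take $p=p'$. The maps $R,R'$ are not PCF, so they are neither Latt\`es maps nor semiconjugate to monomial maps. By Remark \ref{compare} and Theorem \ref{split}, the orbit of $(a,a')$ lies in a curve $\Gamma$. For $n\geq l+l'$, the set $f^n(Z)\times f^n(Z')$ has the form
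$$f^{l'+i}(H_y)\times f^{l+i}(H'_{y'}),\qquad0\leq i<p,\quad(y,y')\in\Gamma.$$
The union of these sets has dimension at most $2k-1$. This proves (ii).

Assume (ii). By Lemma \ref{related}, Proposition \ref{quotient} applies to $Z$. The marked point $a$ is active by Remark \ref{compare}. So it is preperiodic at infinitely many parameters \cite{De}, and $Z_t$ is preperiodic at them. The projection in Lemma \ref{related} remains finite over all but finitely many $t$. For such $t$, if the divisors $Y_{n,t}$ take finitely many values, then so do the $Y'_{n,t}$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{dao}]
After a finite surjective base change, the critical hypersurface of each $f_t$ is the union of the fibers of the critical components. The assertion on stable families then follows from Lemma \ref{passive}. Let $f$ be unstable.

Assume (i). By Lemma \ref{passive}, the passive components are preperiodic, so they are related to every component. Any two active components are related by Theorem \ref{bogo}. This proves (ii).

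Assume (ii), and fix an active component $Z$. By Theorem \ref{bogo}, $Z_t$ is preperiodic for infinitely many $t$. Let $Z'$ be any critical component which is not preperiodic. The last paragraph of the proof of Theorem \ref{bogo} does not use that $Z'$ is active. It shows that $Z'_t$ is preperiodic for all but finitely many of these $t$. There are finitely many critical components, so $f_t$ is PCF for infinitely many $t$.
\end{proof}

\begin{thebibliography}{GTV}

\bibitem[BD]{BD} M. Baker and L. DeMarco, \emph{Special curves and postcritically finite polynomials}, Forum Math. Pi 1 (2013).

\bibitem[BBD]{BBD} F. Berteloot, F. Bianchi and C. Dupont, \emph{Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\P^k$}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[BrD]{BrD} J.-Y. Briend and J. Duval, \emph{Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\C\P^k$}, Acta Math. 182 (1999).

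\bibitem[DJ]{DJ} M. Dabija and M. Jonsson, \emph{Algebraic webs invariant under endomorphisms}, arXiv:0907.3895.

\bibitem[De]{De} L. DeMarco, \emph{Bifurcations, intersections, and heights}, Algebra Number Theory 10 (2016).

\bibitem[DM]{DM} L. DeMarco and N. M. Mavraki, \emph{The geometry of preperiodic points in families of maps on $\P^N$}, preprint.

\bibitem[DGV]{DGV} H. De Th\'elin, T. Gauthier and G. Vigny, \emph{Parametric Lyapunov exponents}, Bull. Lond. Math. Soc. 53 (2021).

\bibitem[Di]{Di} T.-C. Dinh, \emph{Suites d'applications m\'eromorphes multivalu\'ees et courants laminaires}, J. Geom. Anal. 15 (2005).

\bibitem[DNS]{DNS} T.-C. Dinh, V.-A. Nguy\^en and N. Sibony, \emph{Exponential estimates for plurisubharmonic functions and stochastic dynamics}, J. Differential Geom. 84 (2010).

\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. 1998, Springer, 2010.

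\bibitem[Du]{Du} R. Dujardin, \emph{Laminar currents in $\P^2$}, Math. Ann. 325 (2003).

\bibitem[Fa]{Fa} X. Faber, \emph{Equidistribution of dynamically small subvarieties over the function field of a curve}, Acta Arith. 137 (2009).

\bibitem[FG]{FG} C. Favre and T. Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Ann. of Math. Stud. 214, Princeton University Press, 2022.

\bibitem[FP]{FP} C. Favre and J. V. Pereira, \emph{Webs invariant by rational maps on surfaces}, arXiv:1410.3133.

\bibitem[GT]{GT} T. Gauthier and J. Taflin, \emph{Sparsity and uniformity in dynamical Manin--Mumford problems}, arXiv:2610.15169.

\bibitem[GTV]{GTV} T. Gauthier, J. Taflin and G. Vigny, \emph{Sparsity of postcritically finite maps of $\P^k$ and beyond: a complex analytic approach}, Publ. Math. IH\'ES 143 (2026), 1--96.

\bibitem[Gu]{Gu} W. Gubler, \emph{The Bogomolov conjecture for totally degenerate abelian varieties}, Invent. Math. 169 (2007).

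\bibitem[JX1]{JX1} Z. Ji and J. Xie, \emph{DAO for curves}, arXiv preprint, 2023.

\bibitem[JX2]{JX2} Z. Ji and J. Xie, \emph{A proof of DAO}, arXiv:2612.28537.

\bibitem[Le]{Le} G. M. Levin, \emph{Symmetries on a Julia set}, Math. Notes 48 (1990).

\bibitem[NZ]{NZ} C. Noytaptim and X. Zhong, \emph{Unlikely intersections in families of polynomial skew products}, arXiv:2604.04881.

\bibitem[YZ1]{YZ1} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).

\bibitem[YZ2]{YZ2} X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\end{thebibliography}

\end{document}
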